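\documentclass[a4paper,10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\adi}{{\rm adi}}
\newcommand{\ava}{{\rm ava}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{proposition}{Proposition}

\title{Complete Colorings and Maximal Independent Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every graph of achromatic number $k$ has a set of fewer than $k^2+k$ vertices whose deletion leaves at most $k$ maximal independent sets. This yields a polynomial-time algorithm that approximates the achromatic number $\Psi$ within a factor $\sqrt{\Psi}+1$, confirming a conjecture of Chaudhary and Vishwanathan. The best ratio known for $n$-vertex graphs was $O(n\log\log n/\log n)$. If 3SAT requires time $2^{n^{1-o(1)}}$, we also rule out the ratio $2^{(\log n)^{1-\varepsilon}}$. Next, we show that the largest twin-free graph of achromatic number at most $k$ has $(\frac34+o(1))2^k$ vertices, which closes the gap between bounds of M\'at\'e and Erd\H{o}s from 1981. The structure theorem extends to every coloring notion with the Erd\H{o}s-P\'osa property. In particular, it characterizes the digraphs of bounded adichromatic number and the hereditary $\tau$-bounded classes.
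\end{abstract}

\section{Introduction}
Graphs in this paper are finite and simple. Digraphs are finite and have no loops or parallel arcs, but they may contain digons, which count as directed cycles. Logarithms are to base $2$.

A proper coloring of a graph $G$ is \emph{complete} if every two color classes are joined by an edge. The largest number of colors in such a coloring is the \emph{achromatic number} $\Psi(G)$, introduced in~\cite{HHP}. Felsner, Hochst\"attler, Knauer and Steiner~\cite{FHKS} replaced independent sets by acyclic sets. This gives the \emph{adichromatic number} $\adi(D)$ of a digraph and the \emph{a-vertex arboricity} $\ava(G)$ of a graph.

The main question of~\cite{FHKS} is what prevents complete colorings with many colors. One reason is a small feedback vertex set, since both parameters are at most $\tau+1$, where $\tau$ is the minimum size of such a set. For $\ava$ this is qualitatively the only reason, while for $\adi$ it is not~\cite{FHKS}. Similarly, complete bipartite graphs have achromatic number $2$ and no small vertex cover. Classes in which $\tau$ is bounded by a function of the complete coloring parameter are called \emph{$\tau$-bounded} in~\cite{FHKS}. It is left open there to understand this property and to find good lower bounds on $\adi$.

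For the achromatic number the same question has a long history, in two forms. The first is extremal. A graph is \emph{irreducible}, or \emph{twin-free}, if no two vertices have the same neighborhood. Hell and Miller~\cite{HM} proved that only finitely many irreducible graphs have a given achromatic number. M\'at\'e~\cite{Mate} showed that an irreducible graph on $n$ vertices has $\Psi\ge(\frac12-o(1))\log n/\log\log n$, and he reported examples of Erd\H{o}s with $\Psi\le\log n+2$.

The second form is algorithmic. Computing $\Psi$ is NP-hard~\cite{YG}. Chaudhary and Vishwanathan~\cite{CV} approximated it within $O(n/\sqrt{\log n})$ and conjectured that the ratio $O(\sqrt{\Psi})$ can be achieved, see also~\cite{KK}. Kortsarz and Krauthgamer~\cite{KK} verified this for graphs of girth at least five. For general graphs they obtained the ratio $O(n\log\log n/\log n)$, which to our knowledge has not been improved. For bipartite graphs the ratio $O(n^{4/5})$ is known~\cite{KS}. The known hardness factors are at most of order $\sqrt{\log n}$~\cite{KS,HKRS}.

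We approach all these questions through one parameter. Let $\mu(G)$ be the number of maximal independent sets of $G$, and put
$$\theta(G):=\min_{W\subseteq V(G)}\big(|W|+\mu(G-W)\big).$$
It is easy to see that $\Psi\le\theta$. Our main result is the converse $\theta<\Psi^2+\Psi$, which is tight up to a constant factor (Theorem~\ref{graphs}). Its proof is short and constructive. It finds a complete coloring with more than $\sqrt{\Psi}-\frac12$ colors in polynomial time, which proves the conjecture of Chaudhary and Vishwanathan (Theorem~\ref{approx}). In the other direction, a reduction from the densest subgraph problem shows that the ratio $2^{(\log n)^{1-\varepsilon}}$ is impossible under the Almost-Exponential Time Hypothesis (Corollary~\ref{hardness}).

The same structure determines the maximum order of an irreducible graph with $\Psi\le k$ to be $3\cdot2^{k-2}+O(k^8)$ (Theorem~\ref{irreducible}). Hence irreducible graphs satisfy $\Psi\ge\log n+\log\frac43-o(1)$, and the examples of Erd\H{o}s are optimal up to an additive constant.

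Finally, the method applies to every coloring notion with the Erd\H{o}s-P\'osa property (Theorem~\ref{general}). A class of digraphs has bounded adichromatic number if and only if deleting boundedly many vertices leaves boundedly many minimal feedback vertex sets. We deduce a characterization of hereditary $\tau$-bounded classes (Theorem~\ref{taubounded}). For digraphs, the only obstructions are blow-ups of directed cycles, essentially the examples found in~\cite{FHKS} (Corollary~\ref{digraphs}).

\paragraph{Structure of the paper:}
Section~\ref{sec:prelim} sets up a common language and proves a lemma that adds one color to a partial complete coloring. Section~\ref{sec:main} contains the structure theorems. Their applications to approximation, irreducible graphs and $\tau$-boundedness are given in Sections~\ref{sec:approx}, \ref{sec:irreducible} and~\ref{sec:tau}, which are independent of each other. Section~\ref{sec:discuss} lists what remains open.

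\section{Basic notions and observations}\label{sec:prelim}

\subsection{The parameters}
A \emph{system} $\Sigma$ consists of a finite vertex set $V$ and a family of subsets of $V$, called \emph{free}. We require that the empty set and all singletons are free, and that subsets of free sets are free. A \emph{circuit} is an inclusion-minimal set that is not free. We write $\Sigma[U]$ for the restriction to $U$, and $\Sigma-W$ for $\Sigma[V\setminus W]$.

A \emph{complete coloring} of $\Sigma$ is a partition of $V$ into non-empty free sets such that the union of any two is not free. We denote by $\Psi(\Sigma)$ the largest number of classes in a complete coloring. Further, $\tau(\Sigma)$ is the smallest size of a set meeting all circuits, $\nu(\Sigma)$ is the largest number of disjoint circuits, and $\mu(\Sigma)$ is the number of maximal free sets. As above, $\theta(\Sigma)$ is the minimum of $|W|+\mu(\Sigma-W)$ over all $W\subseteq V$. Note that $\theta\le\tau+1$.

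If the free sets are the independent sets of a graph, then $\Psi$ is the achromatic number. If they are the acyclic sets of a digraph, then $\Psi=\adi$, and $\mu$ counts the inclusion-minimal feedback vertex sets. Unless stated otherwise, graphs and digraphs are viewed as systems in these two ways.

A \emph{complete family} is a list $I_1,\ldots,I_r$ of pairwise disjoint free sets such that the union of any two is not free. For $r=1$ we allow $I_1=\emptyset$. Throughout, the system under study has at least one vertex.

\begin{observation}\label{extend}
A complete family with $r$ members extends to a complete coloring with at least $r$ colors. In particular, $\Psi(\Sigma[U])\le\Psi(\Sigma)$ for all $U\subseteq V$.
\end{observation}
\begin{proof}
Take the remaining vertices one at a time. Add each to a class that stays free if there is one, and otherwise let it form a new class.
\end{proof}

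\begin{proposition}\label{upper}
Every system satisfies $\Psi\le\theta$ and $\Psi\le2\nu+1$.
\end{proposition}
\begin{proof}
Fix a complete coloring and a set $W$. At most $|W|$ classes meet $W$. Each other class lies in a maximal free set of $\Sigma-W$, and no two lie in the same one. This gives the first bound. For the second, group the classes into disjoint pairs and take a circuit in the union of each pair.
\end{proof}

\subsection{Adding a color}
Spending a private edge on each pair of colors is a standard way to build complete colorings of graphs, see for instance~\cite{Mate,KK}. We use a version in which the reserved set works for every possible new class.

\begin{definition}
A \emph{link} for a free set $I$ is a set $L$ with $|L|\ge2$ such that $I\cup L$ is not free, but $I\cup L'$ is free for every proper subset $L'$ of $L$.
\end{definition}

\begin{observation}\label{linkorloop}
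Let $I$ be free and let $Q$ be a circuit. Then $Q$ contains a link for $I$, or a vertex $x$ such that $I\cup\{x\}$ is not free.
\end{observation}
\begin{proof}
Take a minimal subset of $Q$ whose union with $I$ is not free.
\end{proof}

\begin{lemma}\label{addcolor}
Let $I_1,\ldots,I_r$ be a complete family and let $C\subseteq[r]$. Let $J$ be a free set such that $I_i\cup J$ is not free for every $i\in C$, and let $L_i$ be a link for $I_i$ for every $i\in[r]\setminus C$. If the sets $I_i$, $L_i$ and $J$ are pairwise disjoint, then their union contains a complete family with $r+1$ members.
\end{lemma}
\begin{proof}
We treat the indices $i\in[r]\setminus C$ one at a time, enlarging $I_i$ and possibly $J$. Choose $v\in L_i$. If $J\cup\{v\}$ is not free, add $v$ to $I_i$. Otherwise, add $v$ to $J$ and add $L_i\setminus\{v\}$ to $I_i$.

In both cases $I_i$ receives a proper subset of $L_i$ and so remains free. The set $J$ remains free as well, and $I_i\cup J$ is now not free. Each $I_i$ changes only in its own step, and all sets only grow. Thus in the end $I_1,\ldots,I_r,J$ is a complete family.
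\end{proof}

As a first application, we show that many disjoint circuits force many colors if all circuits are large.

\begin{lemma}\label{girth}
If every circuit of $\Sigma$ has more than $k$ vertices and $\nu(\Sigma)\ge\binom{k+1}{2}$, then $\Psi(\Sigma)\ge k+1$.
\end{lemma}
\begin{proof}
Fix $\binom{k+1}{2}$ disjoint circuits. For $r=1,\ldots,k+1$ we construct a complete family with $r$ members inside the union of $\binom r2$ of them, starting from $I_1=\emptyset$.

Given $I_1,\ldots,I_r$ with $r\le k$, take $r$ unused circuits $Q_1,\ldots,Q_r$. Let $C$ be the set of indices $i$ for which some $x_i\in Q_i$ makes $I_i\cup\{x_i\}$ not free. The set $J:=\{x_i\mid i\in C\}$ has at most $k$ vertices and is therefore free. By Observation~\ref{linkorloop}, every other $Q_i$ contains a link for $I_i$. Lemma~\ref{addcolor} gives the next family, and Observation~\ref{extend} finishes the proof.
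\end{proof}

\section{Upper bounds for deletion sets}\label{sec:main}
This section complements the inequality $\Psi\le\theta$ with bounds in the other direction. They all come from applying Lemma~\ref{addcolor} for as long as possible.

\begin{theorem}\label{main}
Let $\Sigma$ be a system and let $\rho\ge2$ be an integer. There are a complete family $I_1,\ldots,I_r$, a set $W\supseteq I_1\cup\dots\cup I_r$ and a non-empty set $C\subseteq[r]$ such that, with
$$U_i:=\{v\in V\setminus W\mid I_i\cup\{v\}\text{ is free}\},$$
the following hold.
\begin{enumerate}[(a)]
\item $|W|\le\rho\binom r2+\rho(r-|C|)$.
\item For $i\in C$, the set $U_i$ contains no circuit with at most $\rho$ vertices.
\item Every free set of $\Sigma-W$ is contained in $U_i$ for some $i\in C$.
\end{enumerate}
\end{theorem}
\begin{proof}
We proceed in rounds. Round $r$ starts with a complete family $I_1,\ldots,I_r$ that has at most $\rho\binom r2$ vertices in total. Initially $r=1$ and $I_1=\emptyset$.

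At the start of a round, put $W:=I_1\cup\dots\cup I_r$ and $C:=\emptyset$. For $i=1,\ldots,r$ in turn, look for a link for $I_i$ that has at most $\rho$ vertices and avoids the current set $W$. If there is one, call it $L_i$ and add its vertices to $W$. Otherwise add $i$ to $C$. Then define the sets $U_i$ using the final set $W$.

Property (a) is clear. Suppose that $i\in C$ and that $U_i$ contains a circuit $Q$ with $|Q|\le\rho$. By Observation~\ref{linkorloop} and the definition of $U_i$, the set $Q$ contains a link for $I_i$. This link was available when $i$ was considered, a contradiction. So (b) holds.

If (c) holds, we stop. In this case $C\neq\emptyset$, because the empty set is free. Otherwise some free set $M\subseteq V\setminus W$ is contained in no $U_i$ with $i\in C$. Choose $x_i\in M\setminus U_i$ for every $i\in C$, and put $J:=\{x_i\mid i\in C\}$. Then $J$ is free and avoids $W$, and $I_i\cup J$ is not free for $i\in C$. Lemma~\ref{addcolor} yields a complete family with $r+1$ members. It has at most
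$$\rho\binom r2+\rho(r-|C|)+|C|\le\rho\binom{r+1}2$$
vertices, so we can start the next round. Since $r\le\Psi(\Sigma)$, the process terminates.
\end{proof}

\subsection{Graphs}

\begin{theorem}\label{graphs}
Every graph $G$ with $\Psi(G)=k$ has a set $W$ of fewer than $k^2+k$ vertices such that $\mu(G-W)\le k$. Moreover,
$$k\le\theta(G)<k^2+k.$$
\end{theorem}
\begin{proof}
Apply Theorem~\ref{main} with $\rho=2$. The circuits are the edges, so by (b) the sets $U_i$ with $i\in C$ are independent. By (c), every maximal independent set of $G-W$ equals one of them. Hence $\mu(G-W)\le|C|\le r$. Together with (a) and Proposition~\ref{upper} this gives
\begin{equation}\label{eq:main}
\Psi(G)\le|W|+\mu(G-W)\le r(r-1)+2(r-|C|)+|C|<r^2+r.
\end{equation}
It remains to note that $r\le k$ by Observation~\ref{extend}.
\end{proof}

The quadratic order cannot be improved. For $k\ge2$, a matching with $\binom{k+1}2-1$ edges has $\Psi=k$ and $\theta=\binom{k+1}2$.

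\subsection{Systems with the Erd\H{o}s-P\'osa property}
If circuits can be arbitrarily large, the sets $U_i$ need not be free. However, Lemma~\ref{girth} shows that they contain few disjoint circuits.

\begin{theorem}\label{general}
Let $g$ be a non-decreasing function, and let $\Sigma$ be a system with $\tau(\Sigma[U])\le g(\nu(\Sigma[U]))$ for all $U\subseteq V$. If $\Psi(\Sigma)=k$, then there is a set $W$ with $\mu(\Sigma-W)\le k$ and
$$|W|\le w_g(k):=k\binom{k+1}2+k\cdot g\left(\binom{k+1}2\right).$$
In particular, $k\le\theta(\Sigma)\le w_g(k)+k$.
\end{theorem}
\begin{proof}
If $k=1$, then $V$ is free and we take $W=\emptyset$. Otherwise apply Theorem~\ref{main} with $\rho=k$, and call the resulting set $W'$. As $r\le k$, we have $|W'|\le k\binom{k+1}2$.

Let $i\in C$. All circuits in $U_i$ have more than $k$ vertices, so Lemma~\ref{girth} and Observation~\ref{extend} give $\nu(\Sigma[U_i])<\binom{k+1}2$. Hence some set $T_i$ of at most $g(\binom{k+1}2)$ vertices meets all circuits in $U_i$. Put $W:=W'\cup\bigcup_{i\in C}T_i$. The sets $U_i\setminus W$ with $i\in C$ are free, and every free set of $\Sigma-W$ is contained in one of them. Thus $\mu(\Sigma-W)\le|C|\le k$.
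\end{proof}

Reed, Robertson, Seymour and Thomas~\cite{RRST} proved that there is a function $g$ with $\tau(D)\le g(\nu(D))$ for all digraphs $D$. We may take $g$ non-decreasing, and obtain the following.

\begin{corollary}\label{adi}
Every digraph $D$ with $\adi(D)=k$ has a set $W$ of at most $w_g(k)$ vertices such that $D-W$ has at most $k$ minimal feedback vertex sets. Conversely, if $D-W$ has $m$ minimal feedback vertex sets, then $\adi(D)\le|W|+m$.
\end{corollary}

A recent preprint~\cite{CILNS} gives a polynomial bound for $g$, which makes $w_g$ polynomial. None of our proofs relies on it.

\section{Approximating the achromatic number}\label{sec:approx}

\subsection{The algorithm}

\begin{theorem}\label{approx}
There is a deterministic polynomial-time algorithm that, given a graph $G$, finds a complete coloring with more than $\sqrt{\Psi(G)}-\frac12$ colors. In particular, it approximates the achromatic number within the factor $\sqrt{\Psi(G)}+1\le\sqrt{|V(G)|}+1$.
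\end{theorem}
\begin{proof}
We run the procedure from the proof of Theorem~\ref{main} with $\rho=2$. It has at most $|V(G)|$ rounds. A link of size two for $I_i$ is an edge whose ends have no neighbor in $I_i$, so links are easy to find. The proof of Lemma~\ref{addcolor} is also a polynomial-time procedure.

It remains to test (c), and to find the set $M$ if (c) fails. The sets $U_i$ with $i\in C$ are independent. Hence a maximal independent set of $G-W$ is contained in such a set $U_i$ only if it equals $U_i$. The maximal independent sets of a graph can be listed with polynomial delay~\cite{TIAS}. We list those of $G-W$ until we meet one that differs from all $U_i$ with $i\in C$, and take it as $M$. If the list ends first, then (c) holds. In either case we inspect at most $|C|+1$ sets.

When the procedure stops, \eqref{eq:main} gives $\Psi(G)<(r+\frac12)^2$. We extend the family to a complete coloring as in Observation~\ref{extend}. The ratio follows from $\Psi\le(\sqrt\Psi-\frac12)(\sqrt\Psi+1)$.
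\end{proof}

\subsection{Hardness}
The \emph{Almost-Exponential Time Hypothesis} (Almost-ETH) states that for no constant $\gamma>0$ can 3SAT on $n$ variables be decided in time $O(2^{n^{1-\gamma}})$. We use the following result of Manurangsi, in the form given in the revised version of his paper.

\begin{theorem}[{\cite[Theorem 1]{Manurangsi}}]\label{dks}
Assume Almost-ETH and fix $\varepsilon\in(0,1)$. No polynomial-time algorithm, given an $n$-vertex graph $H$ and an integer $t\le n$, distinguishes the case that $H$ has a clique on $t$ vertices from the case that every $t$-vertex subgraph of $H$ has at most $2^{-(\log n)^{1-\varepsilon}}\binom t2$ edges.
\end{theorem}

Our reduction makes many copies of $H$ compete for a common pool of vertices. On average a copy gets only $t$ vertices, and the number of colors it supports is bounded in terms of the number of edges among them. The copies are placed using a standard Sidon set and the hash functions of Carter and Wegman~\cite{CW}.

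\begin{theorem}\label{reduction}
Given an $n$-vertex graph $H$ with at least one edge and an integer $t$ with $2\le t\le n$, one can construct in polynomial time a graph $G$ on $N\le8n^5$ vertices with the following properties.
\begin{enumerate}
\item If $H$ has a clique on $t$ vertices, then $\Psi(G)\ge N/4$.
\item If every $t$-vertex subgraph of $H$ has at most $\delta\binom t2$ edges, then $\Psi(G)\le2\sqrt\delta\,N$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose a prime $q$ with $n^2\le q\le2n^2$, and identify $V(H)$ with a subset of $\mathbb Z_q$. Put $Y:=\mathbb Z_q^2$, $m:=q^2$ and $X:=Y\times\{0,\ldots,t-1\}$. For $v\in V(H)$ and $y=(a,b)\in Y$, let
$$f_v(y):=\big((av+b)\bmod q\big)\bmod t.$$
For each $j\in Y$ define an injection $\phi_j:V(H)\to X$ by
$$\phi_j(v):=(y,f_v(y)),\qquad\text{where }y=j+(v,v^2),$$
and let $X_j$ be its image.

\paragraph{Claim 1: $|X_j\cap X_{j'}|\le1$ for $j\ne j'$.}
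If $\phi_j(v)=\phi_{j'}(w)$, then $(v-w,v^2-w^2)=j'-j\ne0$. Thus $v\ne w$, and both $v-w$ and $v+w$ are determined by $j'-j$. Since $q$ is odd, so is $v$ determined.

\paragraph{Claim 2: $|\bigcup_{j\in Y}\phi_j(K)|\ge tm/2$ for every set $K$ of $t$ vertices of $H$.}
For fixed $v$, the points $\phi_j(v)$ form the set $\{(y,f_v(y))\mid y\in Y\}$ of size $m$. For $v\ne w$, the map $(a,b)\mapsto(av+b,aw+b)$ is a bijection of $Y$. Hence $f_v$ and $f_w$ agree in at most $q\lceil q/t\rceil\le m/t+q$ points. As $t^2\le q$, the union has size at least
$$tm-\binom t2\left(\frac mt+q\right)=\frac{tm}2+\frac m2-\binom t2q\ge\frac{tm}2.$$

\paragraph{The graph.}
The vertex set of $G$ consists of $X$ and of pairwise disjoint new sets $B_j$ of size $t$, one for each $j\in Y$. Thus $N=2tm\le8n^5$. For every $j\in Y$ and every edge $vw$ of $H$, we add the edge $\phi_j(v)\phi_j(w)$. We also join every vertex of $B_j$ to all vertices outside $B_j\cup X_j$. Note that $B_j$ is independent and has no neighbor in $X_j$. By Claim~1, the graph $G[X_j]$ is isomorphic to $H$.

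Suppose that $K$ is a clique on $t$ vertices in $H$. Assign each point $x\in\bigcup_j\phi_j(K)$ to one index $j$ with $x\in\phi_j(K)$. At most $t$ points are assigned to each $j$, so we can give each point its own vertex $b_x\in B_j$. The sets $\{x,b_x\}$ are disjoint and independent. Two of them with the same index $j$ are joined by an edge of the clique $\phi_j(K)$. Two with different indices $j,j'$ are joined by an edge between $B_j$ and $B_{j'}$. By Claim~2 and Observation~\ref{extend}, $\Psi(G)\ge tm/2=N/4$.

Now suppose that the assumption of the second statement holds. Then every set $S\subseteq V(H)$ spans at most $\delta\binom{\max\{|S|,t\}}2\le\frac\delta2(|S|+t)^2$ edges, by averaging if $|S|\ge t$ and by enlarging $S$ otherwise. Consider a complete coloring of $G$. Let $r_0$ be the number of classes contained in $X$. Then $\binom{r_0}2\le m\binom n2$, so $r_0\le1+qn\le m$.

Every other class meets exactly one set $B_j$ and is contained in $B_j\cup X_j$. Let $r_j$ be the number of classes meeting $B_j$, and let $S_j\subseteq X_j$ be the set of points they use. Any two of these classes are joined by an edge inside $S_j$. Hence $\binom{r_j}2\le\frac\delta2(|S_j|+t)^2$, which gives $r_j\le1+\sqrt\delta(|S_j|+t)$. The sets $S_j$ are pairwise disjoint and $|X|=tm$, so
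$$\Psi(G)\le2m+2\sqrt\delta\,tm=\frac Nt+\sqrt\delta\,N.$$
Since $H$ has an edge, $\delta\binom t2\ge1$ and thus $1/t\le\sqrt\delta$. This proves the second statement.
\end{proof}

\begin{corollary}\label{hardness}
Assume Almost-ETH and fix $\varepsilon\in(0,1)$. No polynomial-time algorithm approximates the achromatic number of $N$-vertex graphs within the factor $2^{(\log N)^{1-\varepsilon}}$.
\end{corollary}
\begin{proof}
We may assume that $\varepsilon$ is rational. Take an instance of Theorem~\ref{dks} with $\varepsilon/2$ in place of $\varepsilon$, so that $\delta=2^{-(\log n)^{1-\varepsilon/2}}$. Instances with $t=1$ or without edges are trivial. For the others, Theorem~\ref{reduction} produces a gap of $1/(8\sqrt\delta)$. As $N\le8n^5$, this exceeds $2^{(\log N)^{1-\varepsilon}}$ for large $n$. The algorithm would therefore distinguish the two cases.
\end{proof}

\section{Irreducible graphs}\label{sec:irreducible}
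Let $h(k)$ be the largest number of vertices of an irreducible graph with achromatic number at most $k$. The bounds of Erd\H{o}s and M\'at\'e~\cite{Mate} place $h(k)$ between $\Omega(2^k)$ and $k^{(2+o(1))k}$. We determine it up to a polynomial error term.

\begin{theorem}\label{irreducible}
For $k\ge2$ we have
$$3\cdot2^{k-2}+k-2\le h(k)\le3\cdot2^{k-2}+O(k^8).$$
\end{theorem}

The analogous problem with $\mu$ in place of $\Psi$ was solved by Cambie and Wagner, using a theorem of Milner on set systems. Their result enters our proof only to obtain the constant $\frac34$ in place of $1$.

\begin{theorem}[\cite{CaWa}]\label{cw}
An irreducible graph with exactly $m\ge2$ maximal independent sets has at most $2^{m-1}+m-1$ vertices.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{irreducible}]
For the lower bound, start with an independent set $W$ of size $k-2$. Add three sets $B_1,B_2,B_3$, each containing one vertex for every subset of $W$, and join each new vertex to its subset. Finally, add all edges between $B_1$ and $B_2$. This graph is irreducible and has $3\cdot2^{k-2}+k-2$ vertices. Deleting $W$ leaves two maximal independent sets, so $\Psi\le k$ by Proposition~\ref{upper}.

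For the upper bound, let $G$ be irreducible with $\Psi(G)\le k$, and put $q:=k^2+k$. Take $W$ and $I_1,\ldots,I_r$ as in the proof of Theorem~\ref{graphs}, and let $R:=V(G)\setminus W$. Then $|W|<q$, and $G[R]$ has at most $k$ maximal independent sets. Each of them has the form $R\setminus N(I_i)$, where $I_i\subseteq W$.

\paragraph{Claim 1: Distinct vertices of $R$ have distinct neighborhoods in $W$.}
Two vertices of $R$ with the same neighbors in $W$ lie in the same maximal independent sets of $G[R]$. For $x,z\in R$, we have $z\notin N(x)$ if and only if some maximal independent set of $G[R]$ contains both $x$ and $z$. Hence the two vertices also have the same neighbors in $R$. Since $G$ is irreducible, they are equal.

\paragraph{Removing rare adjacencies.}
Let $\mathcal A$ consist of all sets $M$ and $M\setminus N(w)$, where $M$ is a maximal independent set of $G[R]$ and $w\in W$. Then $|\mathcal A|\le kq$. We construct $R'\subseteq R$ such that for all $A,B\in\mathcal A$ and $w\in W$:
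\begin{enumerate}[(i)]
\item if $w$ has a neighbor in $A\cap R'$, then it has at least $q$ such neighbors;
\item if there is an edge between $A\cap R'$ and $B\cap R'$, then there are $q$ disjoint such edges.
\end{enumerate}
Start with $R'=R$. Whenever (i) fails, delete the neighbors in question from $R'$. Whenever (ii) fails, delete the vertices of a maximal matching among the edges in question. Each step deletes fewer than $2q$ vertices, and each pair $(A,w)$ or $(A,B)$ causes at most one step. Therefore $|V(G)\setminus R'|=O(k^8)$. It remains to show that $|R'|\le\frac34\cdot2^k$, and we may assume $R'\ne\emptyset$.

Let $M_1,\ldots,M_m$ be the maximal independent sets of $G[R']$. For $w\in W$, let $\mathcal S(w)$ be the family of maximal independent sets of $G[R'\setminus N(w)]$. By extending these sets to maximal independent sets of $G[R]$, we see that $m\le k$, and that every $M_i$ and every member of $\mathcal S(w)$ has the form $A\cap R'$ with $A\in\mathcal A$. Define a bipartite graph $\Gamma$ by joining each $w\in W$ to the members of $\mathcal S(w)\setminus\{M_1,\ldots,M_m\}$.

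\paragraph{Claim 2: Every matching in $\Gamma$ has at most $k-m$ edges.}
Suppose that $w_1S_1,\ldots,w_sS_s$ is a matching with $s=k+1-m$. Consider the $k+1$ pairs $(\emptyset,M_i)$ and $(\{w_j\},S_j)$. In each such pair $(Z,S)$, the set $S$ is a maximal independent set of $G[R'\setminus N(Z)]$. The first entries are pairwise disjoint and the second entries are pairwise distinct. For each pair we build a class that starts as $Z$ and stays inside the independent set $Z\cup S$.

We make the classes adjacent two at a time, adding at most two unused vertices of $R'$ in each step. As $q=2\binom{k+1}2$, fewer than $q$ vertices of $R'$ have been used before any step. Consider two pairs $(Z,S)$ and $(Z',S')$. By symmetry, we may assume that there is a vertex $x\in S\setminus S'$.

If $x\in N(Z')$, then by (i) the vertex of $Z'$ has an unused neighbor in $S$. We add this neighbor to the first class. Otherwise $x\in R'\setminus N(Z')$, and the maximality of $S'$ gives $x$ a neighbor in $S'$. By (ii), some edge between $S$ and $S'$ has both ends unused. We add its end in $S$ to the first class and its end in $S'$ to the second.

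The result is a complete family with $k+1$ members. This contradicts $\Psi(G)\le k$ and proves the claim.

\paragraph{Counting.}
By K\H{o}nig's theorem, $\Gamma$ has a vertex cover $W_0\cup\mathcal S_0$, where $W_0\subseteq W$ and $|W_0|+|\mathcal S_0|\le k-m$. Put $\mathcal F:=\mathcal S_0\cup\{M_1,\ldots,M_m\}$, so that $|W_0|+|\mathcal F|\le k$. The \emph{pattern} of a vertex $x\in R'$ is the set of members of $\mathcal F$ that contain $x$.

For $w\in W\setminus W_0$ we have $\mathcal S(w)\subseteq\mathcal F$, and the union of $\mathcal S(w)$ is $R'\setminus N(w)$. Hence the pattern of $x$ determines whether $x$ is adjacent to $w$. By Claim~1, the vertex $x$ is determined by its pattern and its neighborhood in $W_0$. So it suffices to show that at most $\frac34\cdot2^{|\mathcal F|}$ patterns occur.

If there is a set $S\in\mathcal S_0$, then $S$ is a proper subset of some $M_i$. No pattern contains $S$ without containing $M_i$, which excludes a quarter of all subsets of $\mathcal F$. If $\mathcal S_0=\emptyset$ and $m=1$, only one pattern occurs. Finally, let $\mathcal S_0=\emptyset$ and $m\ge2$. Vertices with the same neighborhood in $G[R']$ have the same pattern. Keeping one vertex for each neighborhood gives an irreducible graph with $m$ maximal independent sets. By Theorem~\ref{cw}, at most $2^{m-1}+m-1\le\frac34\cdot2^m$ patterns occur.
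\end{proof}

\section{Characterizing $\tau$-boundedness}\label{sec:tau}
We follow the general setting of~\cite{FHKS}. Let $\mathcal H$ be a class of (di)graphs, each with at least two vertices. A (di)graph defines a system in which a set is free if it contains no induced copy of a member of $\mathcal H$. A class $\mathcal G$ has the \emph{Erd\H{o}s-P\'osa property} if $\tau$ is bounded by a function of $\nu$ on $\mathcal G$. It is \emph{$\tau_{\mathcal H}$-bounded} if $\tau$ is bounded by a function of $\Psi$ on $\mathcal G$. It is \emph{hereditary} if it is closed under induced sub(di)graphs.

\begin{definition}
An \emph{$(\ell,t)$-blow-up} in a system consists of disjoint sets $V_1,\ldots,V_\ell$ of size $t\ge1$ such that a subset of their union is free if and only if it is disjoint from some $V_j$.
\end{definition}

Since singletons are free, we always have $\ell\ge2$. Every \emph{transversal}, that is, every set with exactly one vertex from each $V_j$, is a circuit. The restriction of the system to a blow-up has $\tau=t$ and $\Psi\le\mu=\ell$.

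\begin{theorem}\label{taubounded}
A hereditary class $\mathcal G$ is $\tau_{\mathcal H}$-bounded if and only if it has the Erd\H{o}s-P\'osa property and for every $\ell$ there is a $t$ such that no member of $\mathcal G$ contains an $(\ell,t)$-blow-up.
\end{theorem}

The missing ingredient is a description of systems with few maximal free sets.

\begin{lemma}\label{blowup}
If $\mu(\Sigma)\le k$ and $\tau(\Sigma)\ge2^kt$, then $\Sigma$ contains an $(\ell,t)$-blow-up with $2\le\ell\le k$.
\end{lemma}
\begin{proof}
Let $M_1,\ldots,M_m$ be the maximal free sets, and call $\{i\mid v\notin M_i\}$ the \emph{type} of a vertex $v$. A set is not free if and only if the types of its vertices cover $[m]$. Delete all vertices whose type occurs fewer than $t$ times. These are fewer than $2^kt$ vertices, so some circuit $\{v_1,\ldots,v_\ell\}$ survives. Its types form a minimal cover of $[m]$. Hence they are distinct and $\ell\le m$. Let $V_j$ consist of $t$ vertices with the type of $v_j$.
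\end{proof}

\begin{proof}[Proof of Theorem~\ref{taubounded}]
Suppose that $\mathcal G$ is $\tau_{\mathcal H}$-bounded. The Erd\H{o}s-P\'osa property follows from $\Psi\le2\nu+1$, as observed in~\cite{FHKS}. An $(\ell,t)$-blow-up induces a member of $\mathcal G$ with $\Psi\le\ell$ and $\tau=t$, so $t$ is bounded in terms of $\ell$.

Conversely, suppose that both conditions hold, and let $g$ be a non-decreasing function with $\tau\le g(\nu)$ on $\mathcal G$. Given $k$, choose $t$ such that no member of $\mathcal G$ contains an $(\ell,t)$-blow-up with $\ell\le k$. By Theorem~\ref{general} and Lemma~\ref{blowup}, every member with $\Psi=k$ has $\tau<w_g(k)+2^kt$.
\end{proof}

For directed cycles, blow-ups can be described explicitly. In the next statement, $g$ is the function from Corollary~\ref{adi}.

\begin{corollary}\label{digraphs}
Let $D$ be a digraph with $\adi(D)=k$ and $\tau(D)\ge w_g(k)+2^kt$. Then $D$ has an induced subdigraph that arises from a directed cycle of length $\ell$, where $2\le\ell\le k$, by substituting an acyclic digraph on $t$ vertices for each vertex.
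\end{corollary}
\begin{proof}
Corollary~\ref{adi} and Lemma~\ref{blowup} give an $(\ell,t)$-blow-up $V_1,\ldots,V_\ell$ with $2\le\ell\le k$. Each $V_j$ is acyclic. Each transversal is a circuit and so induces a chordless directed cycle. For $\ell=2$ this proves the statement.

For $\ell\ge3$, exchanging one vertex of a transversal does not change the directed path on the other $\ell-1$ vertices. This path determines the cyclic order in which the cycle visits the parts, so the order is the same for all transversals. Any two vertices from different parts lie in a common transversal. Hence all arcs from each part to the next are present, and there are no other arcs between parts.
\end{proof}

Conversely, these digraphs have $\adi\le\ell$ and $\tau=t$. If the substituted digraphs have no arcs and $\ell\ge3$, they are exactly the examples used in~\cite{FHKS} to show that digraphs are not $\tau$-bounded. It also follows that the digraphs whose underlying graphs have no $K_{s,s}$ subgraph are $\tau$-bounded for each fixed $s$. This was shown in~\cite{FHKS} for proper minor-closed classes.

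For many undirected patterns, large blow-ups do not exist at all.

\begin{corollary}\label{undirected}
Suppose that every graph in $\mathcal H$ has at least three vertices and at least one edge, and that for some $s$, no $\mathcal H$-free graph has $K_{s,s}$ as a subgraph. Then a hereditary class of graphs is $\tau_{\mathcal H}$-bounded if and only if it has the Erd\H{o}s-P\'osa property.
\end{corollary}
\begin{proof}
Fix $\ell$ and consider an $(\ell,t)$-blow-up. Each transversal induces a member of $\mathcal H$, so $\ell\ge3$ and each transversal spans an edge. As $\ell\ge3$, every set $V_i\cup V_j$ is free. By the K\H{o}v\'ari-S\'os-Tur\'an theorem~\cite{KST}, it spans $O(t^{2-1/s})$ edges. The expected number of edges in a uniformly random transversal is therefore $O(\ell^2t^{-1/s})$. Since this number is at least $1$, the size $t$ is bounded in terms of $\ell$ and $s$. Now apply Theorem~\ref{taubounded}.
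\end{proof}

For example, let $H$ be a planar graph with at least three vertices and an edge, and let $\mathcal H$ consist of all graphs with an $H$-minor. The class of all graphs has the Erd\H{o}s-P\'osa property by a theorem of Robertson and Seymour~\cite{RS}, so it is $\tau_{\mathcal H}$-bounded. The case $H=K_3$ is the main theorem of~\cite{FHKS}.

\section{Discussion}\label{sec:discuss}

\subsection{Approximation and parameterized algorithms}
A gap remains between the ratio $O(\sqrt n)$ of Theorem~\ref{approx} and the conditional lower bound of Corollary~\ref{hardness}. Matchings show that no analysis that compares the output only with $\theta$ can beat the ratio $\Theta(\sqrt\theta)$. A better algorithm would therefore need an upper bound on $\Psi$ that also counts edges. In view of Theorem~\ref{reduction}, it is natural to ask whether approximating the achromatic number is equivalent to approximating the densest subgraph problem, up to polynomial changes in the ratio and logarithmic factors.

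Theorem~\ref{irreducible} also allows us to decide whether $\Psi(G)\ge k$ in time $2^{O(k^3)}+n^{O(1)}$. If the number of distinct neighborhoods exceeds our upper bound on $h(k-1)$, the answer is yes. Otherwise we keep at most $k^2$ vertices with each neighborhood and try all choices of one edge for each pair of colors. Earlier algorithms for this problem appear in~\cite{FHHM,JSSU}. We do not know whether it has a polynomial kernel.

\subsection{The exact order of irreducible graphs}
We made no attempt to optimize the error term $O(k^8)$ in Theorem~\ref{irreducible}. It comes entirely from the vertices outside $R'$, and we know no construction that exceeds our lower bound. Is $h(k)=3\cdot2^{k-2}+k-2$ for all sufficiently large $k$?

\end{document}
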